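\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\AS}{\mathcal{AS}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\pD}{{}^p\!D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
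\newcommand{\mean}[1]{\left\langle#1\right\rangle}
\newcommand{\case}[1]{\medskip\noindent\framebox{#1.}}

\begin{document}
\title{Local Statistics for Zeros of Artin-Schreier $L$-functions\\ with Fourier Support a Power of $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute all $n$-level densities of zeros for the polynomial and odd polynomial families of Artin-Schreier $L$-functions over a fixed large finite field $\F_q$ of any odd characteristic. The Fourier transform of the test function may have support as large as a power of $q$. The densities agree with the unitary and symplectic random matrix models respectively. Over a prime field $\F_p$ we obtain the 1-level density of the polynomial family for support of size $\sqrt p/25-1$.
\end{abstract}

\section{Introduction}

Katz and Sarnak \cite{KS} predict that the zeros of the $L$-functions in a natural family, viewed at the scale of their mean spacing, are distributed like the eigenvalues of a large random matrix from a classical compact group. Over a fixed finite field this is usually known only for test functions whose Fourier transform has small support. In the present work we confirm the prediction for two families of Artin-Schreier $L$-functions, with a support that grows like a power of the size of the field.

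Entin \cite{Ent} computed the 1-level density of the polynomial family for support in $|\tau|<2-2/p$. Entin and Pirani \cite{EP} computed its 2-level density for support in $|\tau|+|\sigma|<2-2/p$, and the 1-level density of the odd polynomial family for support in $|\tau|<1-1/p$. They pointed out that these ranges reach the barrier of the existing methods, and conjectured that no restriction is needed. The limit $q\to\infty$ is governed by the equidistribution theorems of Katz \cite{Kat05}, and moments were studied in \cite{FJL}. For quadratic Dirichlet $L$-functions the analogous barrier for the 1-level density was passed, for large fixed $q$, by Wang \cite{Wan}, using the homological stability results of \cite{BDPW,MPPRW}. Those results rest on a comparison with topology which is not available for wildly ramified families such as ours.

Let $p>2$ be a prime, $q$ a power of $p$ and $\psi$ a nontrivial additive character of $\F_p$. For $f\in\F_q[x]$ of degree $d$ prime to $p$ we put $N=d-1$ and write
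$$L(u,f,\psi)=\exp\Big(\sum_{r\ge1}\frac{u^r}r\sum_{\alpha\in\F_{q^r}}\psi(\tr_{q^r/p}f(\alpha))\Big)=\det(1-q^{1/2}u\Theta_f),\qquad\Theta_f\in\mathrm U(N).$$
We consider two families.
\begin{enumerate}
\item The \emph{polynomial} family $\AS_d^0$ consists of the $f=\sum a_ix^i$ of degree $d$ with $a_i=0$ for all positive multiples $i$ of $p$. We denote the eigenvalues of $\Theta_f$ by $e^{2\pi i\theta_j}$, $1\le j\le N$.
\item The \emph{odd polynomial} family $\AS_d^{0,\mathrm{odd}}$, for odd $d$, consists of the $f\in\AS_d^0$ with $f(-x)=-f(x)$. Here $\Theta_f\in\mathrm{USp}(N)$, and we index the angles by $1\le|j|\le N/2$ so that $\theta_{-j}=-\theta_j$.
\end{enumerate}
For $\Phi\in\mathcal S(\R^n)$ put $\hat\Phi(\tau)=\int\Phi(t)e^{-2\pi i\tau\cdot t}\,\mathrm dt$. The $n$-level density is
$$W_n(f,\psi,\Phi)=\sum_{|j_1|,\ldots,|j_n|\text{ distinct}}\ \sum_{m\in\Z^n}\Phi\big(N(\theta_{j_1}+m_1),\ldots,N(\theta_{j_n}+m_n)\big).$$
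Let $S(t)=\sin(\pi t)/\pi t$. The integrals in the next two theorems are the limits of the Haar means of the same statistic on $\mathrm U(N)$ and $\mathrm{USp}(N)$ \cite[Theorem AD.2.2]{KS}. We denote uniform means by $\mean\cdot$ and set
\begin{equation}\label{eq:region}
\vartheta_n=\frac1{600(n+1)^2},\qquad \Omega_n(q)=\Big\{\tau\in\R^n:\prod_{i=1}^n(1+|\tau_i|)\le24^{-n}q^{\vartheta_n}\Big\}.
\end{equation}

\begin{theorem}[$n$-level density of polynomial family]\label{thm:1}
Let $n\ge1$ and let $\Phi\in\mathcal S(\R^n)$ be fixed. Then
$$\lim_{d\to\infty}\mean{W_n(f,\psi,\Phi)}_{f\in\AS_d^0}=\int_{\R^n}\Phi(t)\det\big(S(t_i-t_j)\big)\,\mathrm dt,$$
uniformly over all odd $q$ such that $\hat\Phi$ is supported in $\Omega_n(q)$.
\end{theorem}

\begin{theorem}[$n$-level density of odd polynomial family]\label{thm:2}
Under the same conditions and with the same uniformity,
$$\lim_{d\to\infty}\mean{W_n(f,\psi,\Phi)}_{f\in\AS_d^{0,\mathrm{odd}}}=\int_{\R^n}\Phi(t)\det\big(S(t_i-t_j)-S(t_i+t_j)\big)\,\mathrm dt.$$
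\end{theorem}

\begin{theorem}[1-level density in large characteristic]\label{thm:3}
Let $\Phi\in\mathcal S(\R)$ with $\hat\Phi$ supported in $[-A,A]$. Then
$$\lim_{d\to\infty}\mean{W_1(f,\psi,\Phi)}_{f\in\AS_d^0}=\int_\R\Phi(t)\,\mathrm dt,$$
uniformly over all odd $q$ with $24(1+A)\le q^{\frac12(1-\frac{1+A}p)}$. This condition holds whenever $1+A\le\sqrt p/25$.
\end{theorem}

\begin{rem}
For $n=2$, Theorem \ref{thm:1} allows the region $(1+|\tau|)(1+|\sigma|)\le q^{1/5400}/576$, to be compared with $|\tau|+|\sigma|<2-2/p$ in \cite{EP}. Thus any compact support is admissible once $q$ exceeds a fixed power of its size, even in characteristic $3$. The constants have not been optimized.
\end{rem}

\begin{rem}
We do not prove the full conjecture of \cite{EP}, which concerns every test function over every $\F_q$. Our ranges improve on the earlier ones only for large $q$, and we do not treat the ordinary family.
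\end{rem}

We expand $W_n$ in irreducible characters and estimate their means by the Lefschetz trace formula. This is the strategy proposed by Sawin \cite{Saw20} for moments, where the necessary vanishing of cohomology was a hypothesis. We need two geometric results. The first bounds the total Betti number of each sheaf by $2\cdot4^N$ times its rank. Bounds linear in the rank, proved by twisting with generic Artin-Schreier sheaves, were found by Hu and Teyssier \cite{HT}, but we need a constant that is only exponential in the dimension. The second result, which is the main one, is the vanishing of cohomology in a range of degrees linear in $N$. Two applications of Artin's vanishing theorem reduce it to a locus at infinity on which $f$ has many highly degenerate critical points. Each of these points then raises the lowest cohomological degree by one.

In section \ref{sec:sheaves} we introduce the sheaves, and in section \ref{sec:betti} we bound their Betti numbers. Section \ref{sec:local} contains the local calculation used in section \ref{sec:vanishing} to prove the vanishing. Theorems \ref{thm:1} and \ref{thm:2} are proved in section \ref{sec:density}. Theorem \ref{thm:3} is proved in section \ref{sec:largep}, independently of sections \ref{sec:local} and \ref{sec:vanishing}.

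\section{Reformulation in terms of $\ell$-adic sheaves}\label{sec:sheaves}

We treat the two families together. Throughout, $n$ is fixed and $N$ is large in terms of $n$ alone. Cohomology is taken over $k=\overline\F_q$ with coefficients in $\Ql\cong\mathbb C$, and Tate twists are omitted. We write $\cL(F)$ for the Artin-Schreier sheaf attached to $\psi$ and a function $F$. The notations $D^{\ge m}$ and $\pD^{\ge m}$ refer to the usual and perverse $t$-structures. We use the following facts \cite[\S\S4.1, 4.2]{BBD} about $\cK\in\pD^{\ge m}(X)$.
\begin{enumerate}
\item[(P1)] If $X$ is affine then $R\Gamma_c(X,\cK)\in D^{\ge m}$ (Artin vanishing).
\item[(P2)] The restriction of $\cK$ to a subscheme defined locally by $u$ equations lies in $\pD^{\ge m-u}$.
\item[(P3)] If the fibres of $g$ have dimension $\le\nu$ then $g^!\cK\in\pD^{\ge m-\nu}$.
\item[(P4)] If $g$ is quasi-finite then $Rg_*\cK\in\pD^{\ge m}$. If $g$ is also affine then $Rg_*$ preserves perversity.
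\end{enumerate}

\subsection{The sheaves of exponential sums}

Let $\tilde V$ be the space of polynomials of degree $\le d$, or of odd such polynomials for the odd family. Let $V\subset\tilde V$ be spanned by the monomials with exponent prime to $p$. Put $D=\dim V$ and $U=\{f\in V:a_d\ne0\}$.

For $f$ of degree $d$ the groups $H^i_c(\A^1,\cL(f))=H^i(\A^1,\cL(f))$ vanish for $i\ne1$. For $i=1$ they form a lisse sheaf $\cF$ of rank $N$, pure of weight $1$, with Frobenius classes $q^{1/2}\Theta_f$ \cite[\S3.7]{Del}. Replacing $f$ by $-f$ gives the dual sheaf. For odd $f$ the cup product and the map $x\mapsto-x$ give a symplectic form on $\cF$.

Katz \cite[Theorem 3.8.2]{Kat05} proved that on the space of all polynomials of a given degree $\ge7$ prime to $p$, with $p$ odd, the geometric monodromy group of this sheaf is $\{\det^p=1\}$ or $\{\det^{2p}=1\}$. We need two consequences.

\begin{lem}\label{lem:monodromy}
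(i) $\det(\Theta_f)^p$ depends only on the leading coefficient of $f$.

(ii) Let $\mu\ge6$ with $p\nmid\mu+1$, and let $\cE$ be the above sheaf of rank $\mu$ on
$$T_\mu=\Big\{w^{\mu+1}+\sum_{0\le m<\mu}t_mw^m\Big\}.$$
The geometric monodromy group of $\cE$ contains $\{g\in\mathrm{GL}_\mu:\det(g)^p=1\}$.
\end{lem}
\begin{proof}
The sheaf $(\det\cF)^p$ has geometric order at most $2$. It is therefore geometrically constant on each affine space $a_d=\mathrm{const}$, which gives (i).

The map $(a,b,g)\mapsto g(ax+b)$ makes $\Gm\times\A^1\times T_\mu$ a Galois cover of degree $\mu+1$ of the space of polynomials of degree $\mu+1$. On this cover the sheaf is pulled back from $T_\mu$. So the group in (ii) is a normal subgroup of Katz's group, of finite index prime to $p$.
\end{proof}

\subsection{Averaging irreducible characters}

Let $G=\mathrm{GL}_N$ for the polynomial family and $G=\mathrm{Sp}_N$ for the odd family, and let $E$ be the standard representation. To a dominant weight $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ we attach the irreducible representation $E_\lambda$, its character $\chi_\lambda$ and the associated lisse sheaf $\cF_\lambda$ on $U$. We denote by $\mean{\chi_\lambda}$ the mean of $\chi_\lambda(\Theta_f)$ over the family.

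We call $\lambda$ \emph{admissible} if it has at most $n$ entries greater than $n$ and at most $n$ entries less than $-n$. We call it \emph{small} if
$$\sum_i|\lambda_i-c|\le N\ \text{ for some }c\in p\Z\quad(G=\mathrm{GL}_N),\qquad\sum_i\lambda_i\le N/2\quad(G=\mathrm{Sp}_N),$$
and \emph{large} otherwise. Our main estimate is the following.

\begin{prop}\label{prop:large}
If $\lambda$ is admissible and large then $|\mean{\chi_\lambda}|\le3\cdot4^Nq^{-\vartheta_nN}\dim E_\lambda$.
\end{prop}

Adding a constant $b$ to $f$ multiplies $\Theta_f$ by $\psi(\tr_{q/p}b)$. Hence for the polynomial family $\mean{\chi_\lambda}=0$ unless
\begin{equation}\label{eq:neutral}
p\mid\textstyle\sum_i\lambda_i.
\end{equation}
Under this condition, and always for the odd family, $\mean{\chi_\lambda}$ is the mean over $U(\F_q)$, a set of size at least $\frac23q^D$. So Proposition \ref{prop:large} follows from Proposition \ref{prop:betti} and from Proposition \ref{prop:vanishing} applied to the dual weight, by Poincar\'e duality, the trace formula and Deligne's theorem \cite{Del}.

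\section{Bounding Betti numbers}\label{sec:betti}

For a complex $\cK$ on $X$ put $b(\cK)=\sum_i\dim H^i_c(X,\cK)$.

\begin{lem}\label{lem:twist}
Let $\cK$ be a constructible complex on $\A^1$ over an algebraically closed field $k_0\supset k$. Let $m\ge2$ be prime to $p$, let $c$ be transcendental over $k_0$, and put $\cK'=\cK\otimes\cL(cx^m)$ over $\overline{k_0(c)}$. Then
$$b(\cK')\ge b(\cK),\qquad b(\cK')\ge(m-1)\sum_i\rk\mathcal H^i(\cK),$$
where $\rk$ is the generic rank.
\end{lem}
\begin{proof}
First let $\cK$ be a simple perverse sheaf. We show in addition that $R\Gamma_c(\cK')$ is concentrated in degree $0$. This is all clear for a punctual sheaf. Otherwise let $s_1,\ldots,s_r$ be the slopes of $\cK$ at $\infty$, and let $a\ge0$ be the sum of its conductors at the finite points. By the Grothendieck-Ogg-Shafarevich formula $b(\cK)=a+\sum(s_i-1)$, unless $\cK$ is constant, in which case $b(\cK)=1$.

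Twisting by $\cL(cx^m)$ lowers the slope of a given irreducible inertia representation of slope $m$ for at most one value of $c$. That value is not transcendental, since all transcendentals are conjugate over $k_0$. So $\cK'$ has slopes $\max(s_i,m)$. Its cohomology is therefore concentrated in degree $0$ and has dimension $a+\sum(\max(s_i,m)-1)$, which gives both inequalities.

For general $\cK$ let $\cK_j$ be the simple constituents of its perverse cohomology sheaves. Then $b(\cK)\le\sum b(\cK_j)$. The concentration in degree $0$ makes the perverse spectral sequence of $\cK'$ degenerate, and gives $b(\cK')=\sum b(\cK_j')$.
\end{proof}

\begin{prop}\label{prop:betti}
For every dominant weight $\lambda$ we have $b(\cF_\lambda)\le2\cdot4^N\dim E_\lambda$.
\end{prop}
\begin{proof}
Let $\cG$ be the restriction of $\cF_\lambda$ to $\A^{D-1}=\{a_d=1\}$. Under the finite \'etale cover $\Gm\times\A^{D-1}\to U$, $(t,f)\mapsto f(tx)$, the sheaf $\cF_\lambda$ pulls back to $\Ql\boxtimes\cG$. Hence $b(\cF_\lambda)\le2b(\cG)$.

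For each coordinate $a_j$ of $\A^{D-1}$ let $m_j$ be the least integer prime to $p$ that exceeds $d/(d-j)$. Then
$$B:=\prod_j(m_j-1)\le\prod_{i=1}^{d-1}\Big(1+\frac di\Big)=\binom{2d-1}{d-1}\le4^N.$$
Put $\cL=\cL(\sum c_ja_j^{m_j})$ with algebraically independent $c_j$. We apply the first inequality of Lemma \ref{lem:twist} to the direct image on each coordinate line in turn, and get $b(\cG)\le b(\cG\otimes\cL)$. The second inequality, with induction applied to the generic fibre over one coordinate, gives
\begin{equation}\label{eq:lower}
b(\cG'\otimes\cL)\ge B\rk\cG'
\end{equation}
for every lisse sheaf $\cG'$ on $\A^{D-1}_k$.

Choose $\cG'$ with $\cG\oplus\cG'=\cF^{\otimes r}\otimes(\cF^\vee)^{\otimes s}$. Up to a shift, the cohomology of $(\cG\oplus\cG')\otimes\cL$ is that of the Artin-Schreier sheaf of
$$\sum_{i=1}^{r+s}\pm\Big(x_i^d+\sum_ja_jx_i^j\Big)+\sum_jc_ja_j^{m_j}.$$
As $1/m_j+j/d<1$, the Newton polyhedron of this polynomial is a simplex. Its outer face carries the diagonal polynomial $\sum\pm x_i^d+\sum c_ja_j^{m_j}$, whose exponents are prime to $p$. So the polynomial is convenient and nondegenerate. By \cite{AS,DL} its cohomology lies in the middle degree and has dimension $N^{r+s}B$. Subtracting (\ref{eq:lower}) gives $b(\cG\otimes\cL)\le B\rk\cG$.
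\end{proof}

\section{Nearby cycles at infinity}\label{sec:local}

\subsection{A model for traceless tensors}

For the odd family let $C=\A^1$ and $\iota(x)=-x$. For the polynomial family let $C=\A^1\sqcup\A^1$ and let $\iota$ exchange the two lines. In the latter case we regard $f$ as the function equal to $f$ on the first line and to $-f$ on the second. In both cases $f\circ\iota=-f$.

Let $I$ be a finite set of \emph{particles}, each assigned a component $C_a$ of $C$. Let $I_0\subset I$ be a subset of \emph{marked} particles. Put
$$X=\prod_{a\in I}C_a\ \subset\ \bar X=(\PP^1)^I,\qquad F(x,f)=\sum_{a\in I}f(x_a).$$
For a set $\m$ of disjoint pairs of marked particles, let $Z_\m\subset X$ be defined by $x_a=\iota x_b$ for $\{a,b\}\in\m$. Let $\cC$ be the complex whose term in degree $j\ge0$ is $\bigoplus_{|\m|=j}(\Ql)_{Z_\m}$, with the alternating sum of the restriction maps as differential. Its stalk at $x$ is the augmented cochain complex of the simplicial complex $\{\m:x\in Z_\m\}$. The complex $\cC^\vee=R\mathcal Hom(\cC,\Ql)$ has a filtration with graded pieces
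\begin{equation}\label{eq:graded}
(\Ql)_{Z_\m}[-|\m|].
\end{equation}
On $Z_\m$ the function $F$ does not involve the paired particles.

\begin{lem}\label{lem:koszul}
Assume $N\ge|I_0|$ for the polynomial family and $N\ge2|I_0|$ for the odd family. For $f$ of degree $d$, the complex $R\Gamma(X,\cC^\vee\otimes\cL(F))[|I|]$ is concentrated in degree $0$. There it is the part of $\bigotimes_aH^1(C_a,\cL(f))$ which is traceless in the marked factors. The same holds in families.
\end{lem}
\begin{proof}
The dual complex is $R\Gamma_c(X,\cC\otimes\cL(-F))[|I|]$. Each $Z_\m$ contributes to a single degree, since a pair contributes $H^2_c(\A^1)$. The differentials are the contractions given by the cup product. Up to the unmarked factors, our complex is thus the multilinear part of the Koszul complex of the quadrics $\langle v_a,v_b\rangle$, where there is one vector or covector $v_a$ for each marked particle. In the stated range these quadrics form a regular sequence, so there is no higher homology (see \cite{SSW}).
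\end{proof}

Permutations of the particles act on the tensor product with the usual Koszul sign, which we absorb in the choice of projectors.

\subsection{Factorization over the critical points}

Let $s$ be the coordinate on the strict henselization of $\A^1$ at $0$. Over its generic point, let $j$ be the inclusion of $X\times\{a_d\ne0\}$ in $\bar X\times\tilde V$. We study the nearby cycles
$$\Psi=R\Psi\,Rj_*\big(\cC^\vee\otimes\cL(F/s)\big)[|I|]$$
on $\bar X\times\tilde V$. The functor $R\Psi$ preserves perversity and commutes with external products \cite[4.5, 4.7]{Ill}.

\begin{lem}\label{lem:support}
Suppose that $I_0=\emptyset$ and $f'\ne0$. Then $\Psi_{(x,f)}\in D^{\ge0}$, and this stalk vanishes unless every finite $x_a$ is a zero of $f'$.
\end{lem}
\begin{proof}
If $x_a$ is finite and $f'(x_a)\ne0$, we may use $t=f(x_a)$ as an \'etale coordinate in place of $x_a$. This splits off the factor $R\Psi\cL(t/s)$, which is zero \cite[1.3.1.2]{Lau}. So near our point the perverse sheaf $\Psi[\dim\tilde V]$ has support of dimension at most $\dim\tilde V$, which gives the first claim.
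\end{proof}

\begin{lem}\label{lem:reduce}
For the polynomial family assume that the numbers of particles on the two lines are congruent modulo $p$. Then the same construction with $V$ in place of $\tilde V$ gives $\Psi|_{\bar X\times V}$.
\end{lem}
\begin{proof}
By the assumption, $F$ does not involve $a_0$. Extract $p$-power roots of $s$ and of the coefficients $a_{p^im}$, $i\ge1$. This does not affect nearby cycles. Since $\cL(g^p)\cong\cL(g)$, the sheaf $\cL(F/s)$ is now pulled back from $V$ under the smooth map with coordinates
$$a_m+\sum_{i\ge1}s^{1-p^{-i}}a_{p^im}^{p^{-i}}\qquad(p\nmid m).$$
At $s=0$ this map is the projection to $V$.
\end{proof}

The next lemma is the algebraic form of the classical versality theorem.

\begin{lem}\label{lem:versal}
Let $g(c,w)$ be an algebraic power series in parameters $c=(c_i)$ and a variable $w$. Suppose that $f=g(0,w)$ is a polynomial and that $f'$ vanishes to order $\mu<\infty$ at $0$. Then
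$$g=f(\varphi)+\sum_{0\le m<\mu}t_m\varphi^m$$
for algebraic power series $t_m(c)\equiv0$ and $\varphi(c,w)\equiv w$ modulo $(c)$. To first order in $c$ we have $\sum t_mw^m\equiv g-f\pmod{w^\mu}$.
\end{lem}
\begin{proof}
Given a solution modulo $(c)^i$, divide the error by $f'$ with remainder of degree less than $\mu$ in $w$. Adding the quotient to $\varphi$ and the remainder to $\sum t_mw^m$ gives a solution modulo $(c)^{i+1}$. So there is a formal solution with $t_m$ independent of $w$. By Popescu's nested approximation theorem \cite{Pop} there is an algebraic solution with the same property. The last assertion follows from the equation.
\end{proof}

\begin{prop}\label{prop:local}
Let $0\ne f\in V$ and $x\in\bar X$. For each $\iota$-orbit $z$ in the completion of $C$, let $m_z$ be the number of marked particles with $x_a\in z$. There is a decomposition $\Psi_{(x,f)}=\bigotimes_z\Psi_z$, compatible with permutations of coinciding particles that preserve $I_0$, such that:
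\begin{enumerate}
\item[(i)] $\Psi_z\in D^{\ge-m_z/2}$.
\item[(ii)] Suppose $z=\{y,\iota y\}$ consists of two finite points, and $\mu=\mathrm{ord}_yf'\ge\max(m_z,1)$. Form the tensor product of one copy of $\cE$ for each particle at $y$ and one copy of $\cE^\vee$ for each particle at $\iota y$. Then $\Psi_z=R\Gamma(T_\mu,\mathcal T)$, where $\mathcal T$ is the part of this product which is traceless in the marked factors.
\end{enumerate}
\end{prop}
\begin{proof}
Let $g$ be the universal polynomial near $f\in\tilde V$. Apply Lemma \ref{lem:versal} at one point $y$ of each occupied finite orbit, and transport the new coordinate by $\iota$. At infinity the same proof, dividing by $xf'(x)$ in $x^dk[[1/x]]$, gives
$$g=f(\varphi)+\sum_{\deg f<m\le d}t_m\varphi^m$$
with $\varphi/x$ a unit. If $\deg f<d$, the condition $a_d\ne0$ becomes $t_d\ne0$. For the odd family we run the proof at $0$ and $\infty$ with odd series. Then $\varphi$ commutes with $\iota$ and only odd $m$ occur.

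Taken together, the parameters $t_m$ at all these points define a smooth map from an \'etale neighbourhood of $f$. Indeed the polynomials of degree less than $\deg f'$ give all residues modulo $f'$, while the monomials of degree greater than $\deg f$ give the parameters at infinity. For the odd family take odd parts. The new coordinates preserve the $Z_\m$. So near $(x,f)$ our complex is a smooth pullback of an external product, with one factor for each occupied finite orbit and one for infinity. This gives the decomposition.

If there are no marked particles, apply the decomposition to the particles in $z$ alone. It exhibits $\Psi_z$ as a summand of a stalk covered by Lemma \ref{lem:support}, so $\Psi_z\in D^{\ge0}$. The general case of (i) follows from (\ref{eq:graded}).

For (ii) write $f(y+w)=Q(w)^p+f_0(w)$, where $\deg Q\le\mu/p$ and $f_0$ vanishes to order $\mu+1$, which is prime to $p$. As in Lemma \ref{lem:reduce} we may replace $Q^p$ by $s^{1-1/p}Q$. This term is removed by a translation of the $t_m$ which is trivial at $s=0$. Now take $f_0^{1/(\mu+1)}$ as the coordinate and apply Lemma \ref{lem:versal} again. The change of parameters is \'etale. Hence $\Psi_z$ is the stalk at the origin of the nearby cycles of $\cC^\vee\otimes\cL(F/s)[r]$ on $\A^r\times T_\mu$, where $r$ is the number of particles in $z$.

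This complex is equivariant for the action of $\Gm$ that gives $w,t_m,s$ the positive weights $1,\mu+1-m,\mu+1$. So the inertia representations $H^i(\Psi_z)$ are isomorphic to their pullbacks under all dilations of $s$. Such representations are tame, by a result of Verdier (\cite[\S1]{Ver}, see also \cite[\S4.1]{Kat88}). Thus $\Psi_z$ is the limit, over the covers $s=\sigma^l$ with $p\nmid l$ and $\mu+1\mid l$, of the stalks at the origin of the direct images from $\sigma\ne0$. (This limit is taken with finite coefficients.)

Since the action is contracting, each such stalk is the cohomology of $\A^r\times T_\mu\times\Gm$. The action identifies this space, with its complex, with the product of the fibre $\sigma=1$ and $\Gm$. The group $H^1(\Gm)$ dies in the limit. Therefore $\Psi_z=R\Gamma(\A^r\times T_\mu,\cC^\vee\otimes\cL(F))[r]$, and Lemma \ref{lem:koszul} in degree $\mu+1$ gives (ii).
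\end{proof}

\section{Vanishing of low-degree cohomology}\label{sec:vanishing}

Throughout the present section we put
$$h=n+1,\qquad v=\left\lfloor\frac N{285h^2}\right\rfloor,\qquad K=19v.$$
Since $N$ is large, $v\ge2\vartheta_nN$.

\begin{prop}\label{prop:vanishing}
Let $\lambda$ be admissible and large, and assume (\ref{eq:neutral}) for the polynomial family. Then $H^i(U,\cF_\lambda)=0$ for $i<v$.
\end{prop}

\subsection{Splitting off rectangles}

We denote by $S_\alpha$ the Schur functor of a partition $\alpha$, and by $(w^h)$ the rectangle with $h$ rows of length $w$.

\begin{lem}\label{lem:embed}
Let $\lambda$ be admissible and large. There are integers $w_\pm\ge0$ with $w_++w_-\le2h$, and partitions $\alpha,\beta$ with $\alpha_h,\beta_h\le n$, such that
\begin{equation}\label{eq:gap}
\text{no multiple $a$ of $p$ satisfies }\ w_+-n\le a\le n-w_-,
\end{equation}
and such that $E_\lambda$ occurs in
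\begin{equation}\label{eq:model}
\Big[\big(S_{(w_+^h)}E\otimes S_{(w_-^h)}E^\vee\big)^{\otimes K}\Big]_{\mathrm{traceless}}\otimes S_\alpha E\otimes S_\beta E^\vee.
\end{equation}
\end{lem}
\begin{proof}
We use the PRV theorem \cite{Kum}: if $\omega,\eta$ are extreme weights of two irreducible representations, then their tensor product contains the irreducible representation with extreme weight $\omega+\eta$. In particular $S_{(w^h)}^{\otimes K}$ contains the Schur functors of $(w^{Kh})$ and $((Kw)^h)$. It suffices to find an extreme weight $\omega$ of a constituent of the traceless factor such that $\eta=\lambda-\omega$ is conjugate to an admissible weight. The positive and negative parts of that weight then serve as $\alpha$ and $\beta$.

\case{The polynomial family} Put $c=\lambda_{Kh}$ and $c'=\lambda_{N+1-Kh}$, so that $-n\le c'\le c\le n$.

If $c'<c$, take $(w_+,w_-)=(n+c,n+1-c)$. If $c'=c$ and $p\nmid c$, take $(w_+,w_-)=(n+c,n-c)$. In both cases let $\omega$ have $w_+$ in the first $Kh$ places, $-w_-$ in the last $Kh$ places and $0$ elsewhere. Then $-n\le\eta_i\le\lambda_i$ in the first $Kh$ places and $\lambda_i\le\eta_i\le n$ in the last $Kh$ places, as required.

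If $c'=c$ and $p\mid c$, then
$$N<\sum|\lambda_i-c|\le4nKh+2n\max|\lambda_i|.$$
Since $Kh\le N/(15h)$, this gives $\max|\lambda_i|\ge2Kh$. By duality we may assume $\lambda_1\ge2Kh$. Take $(w_+,w_-)=(n+1+c,n-c)$. Let $\omega$ have $Kw_+$ in the first place and in the last $n$ places, $-w_-$ in the places $Kh+1,\ldots,2Kh$, and $0$ elsewhere. Then $\eta_i>n$ only for $i\le n$, and $\eta_i<-n$ only for $i>N-n$.

\case{The odd family} Here $E^\vee=E$, and we take $w_\pm=h$ and $\beta=\emptyset$. If $\lambda$ has at least $2Kh$ nonzero parts, take $\omega=(h^{2Kh})$. Then $|\eta_i|\le n$ for $i>n$.

Otherwise $N/2<\sum\lambda_i\le n(\lambda_1+2Kh)$, so $\lambda_1-\lambda_{h+1}\ge2Kh$. In this case we use that the triples $(\lambda,\kappa,\alpha)$ with $E_\lambda\subset E_\kappa\otimes E_\alpha$ form a semigroup. In terms of the fundamental weights $\varpi_i$, with $\varpi_0=0$, the semigroup contains every $(\varpi_i,0,\varpi_i)$. By PRV it contains $(\varpi_i,\varpi_h,\varpi_{h-i})$ for $1\le i\le h$. Write $\lambda$ as a sum of fundamental weights. Use the second kind of triple for $2Kh$ of them, and the first kind for the others. This gives $\kappa=((2Kh)^h)$ and $\alpha_h\le\lambda_h\le n$.
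\end{proof}

\begin{lem}\label{lem:noinv}
Let $\mu\ge4h^2$ with $p\nmid\mu+1$, let $w_\pm$ satisfy (\ref{eq:gap}), and let $\alpha_h,\beta_h\le n$. Then the sheaf
$$\big[S_{(w_+^h)}\cE\otimes S_{(w_-^h)}\cE^\vee\big]_{\mathrm{traceless}}\otimes S_\alpha\cE\otimes S_\beta\cE^\vee$$
has no nonzero global section on $T_\mu$.
\end{lem}
\begin{proof}
Otherwise, by Lemma \ref{lem:monodromy}(ii), the corresponding representation of $\mathrm{GL}_\mu$ contains $\det^a$ with $p\mid a$. Its first factor is irreducible of highest weight $\omega=(w_+^h,0,\ldots,0,(-w_-)^h)$. So the highest weight $\omega-a$ occurs in the tensor product of $S_\beta$ and the dual of $S_\alpha$. By the Littlewood-Richardson rule $\omega_h-a\le\beta_h$ and $\omega_{\mu+1-h}-a\ge-\alpha_h$. This contradicts (\ref{eq:gap}).
\end{proof}

\subsection{Proof of Proposition \ref{prop:vanishing}}

Take one particle for each tensor factor $E$ or $E^\vee$ in (\ref{eq:model}), and mark those in the traceless part. For the polynomial family the factors $E$ and $E^\vee$ go to the first and second line respectively. The marked particles form $K$ \emph{blocks}, each with $hw_+$ positive and $hw_-$ negative particles. Their total number is $M\le2h^2K$.

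Let $\bar V=\PP(V\oplus k)=V\sqcup H$, where $H=\PP(V)$. With $j:X\times U\to\bar X\times\bar V$ the inclusion, put
$$\cP=Rj_*\big(\cC^\vee\otimes\cL(F)\big)[|I|].$$
Let $\mathfrak S$ be the product of the symmetric groups belonging to the Schur functors in (\ref{eq:model}), and let $\varepsilon$ be the product of their Young projectors. By Lemmas \ref{lem:koszul} and \ref{lem:embed} it suffices to prove that $\varepsilon R\Gamma(\bar X\times\bar V,\cP)\in D^{\ge v}$.

Choose $y_1,\ldots,y_K$ on the first component of $C$ so that the $2K$ points $y_t,\iota y_t$ are distinct. The \emph{home} of a particle of block $t$ is $y_t$ if it is positive and $\iota y_t$ if it is negative. At a point of $\bar X$, a marked particle away from its home is a \emph{stray}. For $J\subset I_0$ let $\bar X_J$ be the locus where $J$ is exactly the set of marked particles at home. Let $Y\subset\bar X$ be the closed $\mathfrak S$-stable set of points with at most $6v$ strays.

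\case{Step 1: restriction to $Y$} We show that
\begin{equation}\label{eq:step1}
R\Gamma_c(\bar X_J\times\bar V,\cP)\in D^{\ge(M-|J|)/6}.
\end{equation}
Integrating out the unmarked particles gives a lisse sheaf $\cG$ on $U$. The direct image of $\cP$ on $(\PP^1)^{I_0}$ is the $*$-extension of
$$\cK=R\mathrm{pr}_*\big(\cC^\vee\otimes\cL(\langle c(x),f\rangle)\otimes\cG\big)[M]$$
from $\A^{I_0}$. Here $\mathrm{pr}$ is the projection along $U$, and $c:\A^{I_0}\to V^*$ is given by $\langle c(x),f\rangle=\sum_{a\in I_0}f(x_a)$. The complex $\cN=R\mathrm{pr}_*(\cL(\langle\xi,f\rangle)\otimes\cG)[2D]$ on $V^*$ is the Fourier transform of the $*$-extension of $\cG[D]$. It is therefore perverse \cite[\S1.3]{Lau}.

Stratify $\A^{I_0}$ by the pattern of the relations $x_a=x_b$ and $x_a=\iota x_b$, where $a=b$ is allowed. On a stratum the particles fall into \emph{clusters}, one for each occupied $\iota$-orbit. A cluster has \emph{type} $(r,r')$, with $r\ge r'$, if its orbit has two points carrying $r$ and $r'$ particles. For the odd family there may also be a cluster at $0$. The closure of the stratum in $(\PP^1)^{I_0}$ is a product of projective lines, one for each cluster having a type.

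The complex $\cK$ is an iterated extension of the $Ri_*i^!\cK$, where $i$ runs over the inclusions of the strata. By base change,
$$i^!\cK=(i^*\cC)^\vee\otimes(ci)^!\cN[-M].$$
Here $i^*\cC$ is constant and is a tensor product over the clusters. Let $\delta$ be its top nonzero cohomological degree. Let $\nu$ be the number of clusters of type $(r,r')$ with $p\mid r-r'$, and let $u$ be the number of clusters meeting $J$.

Since $4M\le d$, Hermite interpolation lets us prescribe $f'$, for $f\in V$, at one point of each cluster having a type. So the differential of $ci$ has kernel of dimension $\nu$, and the fibres of $ci$ have dimension at most $\nu$. On the closure of the stratum, the conditions defining $\bar X_J$ are either inconsistent, or they fix $u$ coordinates and confine each remaining coordinate to an affine curve. By (P3), (P4), (P2) and (P1), the stratum contributes to (\ref{eq:step1}) only in degrees at least $M-\delta-\nu-u$.

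This bound is a sum over the clusters. A cluster of type $(1,1)$ makes $i^*\cC$ acyclic, so we may assume there is none. The other clusters contribute as follows.
\begin{itemize}
\item Type $(1,0)$ contributes $0$ if its particle lies in $J$, and $1$ otherwise.
\item Types $(2,0)$, $(2,1)$ and $(2,2)$ add $0$, $1$ and $1$ to $\delta$. (For $(2,2)$ the simplicial complex consists of two disjoint edges.) As $p>2$, each contributes at least $1$.
\item Type $(r,r')$ with $r\ge3$ adds at most $r'$ to $\delta$, so it contributes at least $r-2\ge(r+r')/6$.
\item In the odd family, a cluster of $r$ particles at $0$ contributes at least $r/2$.
\end{itemize}
Each cluster thus contributes at least a sixth of the number of its particles outside $J$. This proves (\ref{eq:step1}). In degrees less than $v$ we may therefore replace $\bar X$ by $Y$.

\case{Step 2: forcing degenerate critical points} Let $V'\subset V$ be the space of $f$ such that $f'$ vanishes to order at least $4h^2$ at every $y_t$, and let $H'=\PP(V')\subset H$. We count the elements of $\tilde V$ that vanish to order $4h^2+1$ at the $y_t$, modulo the $p$-th powers among them. For either family this gives
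\begin{equation}\label{eq:dim}
\dim V'\ge\tfrac13\big(d-2K(4h^2+1)\big)\ge M+v,
\end{equation}
because $d\ge15h^2K$. Let $\cQ$ be the direct image of $\cP|_{Y\times\bar V}$ on $\bar V$. We claim that
\begin{equation}\label{eq:depth}
\cQ|_V\in\pD^{\ge D-M},\qquad\cQ|_H\in\pD^{\ge D-1-M}.
\end{equation}

The constant sheaf on $Y$ is an iterated extension of the constant sheaves on sets $\bar X_J$, extended by zero. Each of these has a right resolution by sums of constant sheaves on the closures of sets $\bar X_{J'}$. So we may replace $Y$ by the closed set where the particles of some $J$ are at home.

We may also replace $\cC^\vee$ by one of the pieces (\ref{eq:graded}). Integrating out a pair in $\m$ then gives $\Ql[1]$ or $0$. We are left with $\cP^0[|\m|]$, where $\cP^0$ is the analogue of $\cP$ for the unpaired particles, with none of them marked. We restrict it to the locus where $u$ given particles are at home, with $u+|\m|\le M$.

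Over $V$, the direct image of this restriction of $\cP^0$ is the $*$-extension from $U$ of a lisse sheaf shifted by $[u]$. It lies in $\pD^{\ge D-u}$. Over $H$, the restriction lies in $\pD^{\ge D-1-u}$ by (P2), since $\cP^0[D]$ is perverse. In the smooth chart $(f,s)\mapsto[f:s]$ of $\bar V$, the stalks along $H$ are the inertia cohomology of the nearby cycles. By Lemmas \ref{lem:reduce} and \ref{lem:support} the support is therefore finite over $H$. Now (P4) gives (\ref{eq:depth}).

Choose a flag of linear subspaces between $H'$ and $H$. It divides $\bar V\setminus H'$ into affine spaces of dimensions $l\ge\dim V'$. On each of them $\cQ$ lies in $\pD^{\ge l-M}$, by (\ref{eq:depth}) and (P2). So (P1) and (\ref{eq:dim}) give $R\Gamma_c(\bar V\setminus H',\cQ)\in D^{\ge v}$. It remains to prove that $\varepsilon R\Gamma(Y\times H',\cP)\in D^{\ge v}$.

\case{Step 3: the stalks} We push forward to $(Y/\mathfrak S)\times H'$. Global sections and inertia invariants are left exact. So it suffices to show, for every $\mathfrak S$-orbit $O\subset Y$ and every $0\ne f\in V'$, that
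$$\varepsilon\bigoplus_{x\in O}\Psi_{(x,f)}\in D^{\ge v}.$$
Fix $x\in O$. By Proposition \ref{prop:local} and Frobenius reciprocity, this complex is a direct sum of tensor products $\bigotimes_z\Psi_z'$. Here $\Psi'_z$ is a summand of $\Psi_z$, cut out by Schur functors whose diagrams are contained in the corresponding diagrams in (\ref{eq:model}).

Call block $t$ \emph{clean} if all its particles are at home and no stray lies in $z_t=\{y_t,\iota y_t\}$. Each stray spoils at most two blocks, so at least $K-12v$ blocks are clean. For a clean block, Proposition \ref{prop:local}(ii) shows that $\Psi'_{z_t}$ is the cohomology of a sheaf as in Lemma \ref{lem:noinv}. Hence $\Psi'_{z_t}\in D^{\ge1}$.

For any other orbit $z$, containing $s_z$ strays, we have $\Psi_z\in D^{\ge-s_z}$. Indeed if $z$ is one of the $z_t$ and $s_z\le2h^2$, then $m_z\le4h^2$ and Proposition \ref{prop:local}(ii) applies. Otherwise $m_z\le2s_z$ and we use Proposition \ref{prop:local}(i). The tensor product therefore lies in degrees at least $(K-12v)-6v=v$. This proves Proposition \ref{prop:vanishing}, and with it Proposition \ref{prop:large}.\qed

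\section{$n$-level density for the polynomial and odd polynomial families}\label{sec:density}

We may assume that $\Omega_n(q)$ is nonempty, which implies $q^{1/8}\ge96n$. In this section implicit constants depend at most on $n$ and $\Phi$.

\subsection{The contribution of small weights}

For small weights the means are coefficients of an Euler product, as in \cite{Saw20}.

\begin{prop}\label{prop:small}
We have $\sum|\mean{\chi_\lambda}|=O(1)$, where the sum is over the small admissible $\lambda$.
\end{prop}
\begin{proof}
Replacing $ax^{pm}$ by $a^{1/p}x^m$ does not change the $L$-function. So we may average over the elements of $\tilde V(\F_q)$ of degree $d$. We fix the leading coefficient. For a monic prime $P$ let $X_P$ be the value of $\psi$ at the absolute trace of $f\bmod P$. Then
\begin{equation}\label{eq:explicit}
\tr\Theta_f^m=-q^{-m/2}\sum_{\deg P\mid m}(\deg P)X_P^{m/\deg P}.
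\end{equation}
Let $s_\alpha(z)$ be the Schur function, written in terms of the power sums $z_m$, and give $z_m$ weight $m$.

\case{The polynomial family} Write $\lambda-c=(\alpha;\beta)$, with positive part $\alpha$ and negative part $\beta$, where $p\mid c$ and $w=|\alpha|+|\beta|\le N$. Admissibility gives $|c|\le n+1$, so $\alpha$ and $\beta$ have Durfee squares of side at most $3n$. By Lemma \ref{lem:monodromy}(i), $\det(\Theta_f)^c$ is a constant of modulus $1$. In weights up to $N$, Koike's formula \cite{Koi} reads
$$\sum_{\alpha,\beta}\chi_{(\alpha;\beta)}(\Theta)s_\alpha(z)s_\beta(z')=\exp\sum_m\frac{z_m\tr\Theta^m+z'_m\tr\Theta^{-m}-z_mz'_m}m.$$
For distinct primes of total degree at most $N$, the $X_P$ are independent uniform $p$-th roots of unity, by the Chinese Remainder Theorem. So in weights up to $N$ the mean of the right hand side agrees with its expectation $\mathcal Z$ for fully independent $X_P$.

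Take $|z_m|,|z_m'|\le q^{m/8}$, and set the variables with $m>N$ to zero. Since $p>2$, a prime of degree $l$ contributes $q^{-l}z_lz'_l+O(q^{-9l/8})$ to $\log\mathcal Z$. There are $q^l/l+O(q^{l/2})$ such primes, so the main terms cancel $-\sum z_lz_l'/l$. Hence $\mathcal Z=O(1)$. By Cauchy's estimate its coefficients of weight $w$ are $O(q^{-w/8})$.

The coefficient of $s_\alpha(z)s_\beta(z')$ is a sum of at most $2^w$ of these coefficients, multiplied by values of the symmetric group characters attached to $\alpha$ and $\beta$. The character attached to $\alpha$ has degree at most $(6n)^{|\alpha|}$. Indeed a standard tableau is determined by assigning each entry to one of the first $3n$ rows or columns. The same holds for $\beta$. Thus $\mean{\chi_\lambda}=O((12nq^{-1/8})^w)$. There are $O(4^w)$ weights $\lambda$ with a given $w$, so the sum is $O(1)$.

\case{The odd family} In weights up to $N/2$ we use Littlewood's formula
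$$\sum_\lambda\chi_\lambda(\Theta)s_\lambda(z)=\exp\sum_m\frac{z_m\tr\Theta^m-\frac12z_m^2+\frac12z_{2m}}m.$$
Write $f=xg(x^2)$ with $\deg g=N/2$, and group the primes in (\ref{eq:explicit}) by the prime of $\F_q[x^2]$ below them. A split prime gives two values $X,X^{-1}$. These $X$ are independent and uniform for split primes of total degree at most $N/2$. The inert primes and the ramified prime give $X_P=1$.

A split prime of degree $l$ contributes $q^{-l}z_l^2+O(q^{-9l/8})$ to $\log\mathcal Z$. An inert one contributes $-q^{-l}z_{2l}+O(q^{-9l/8})$, and the ramified prime contributes $O(1)$. There are $q^l/(2l)+O(q^{l/2})$ primes of each of the first two kinds. So again $\mathcal Z=O(1)$, and we conclude as before.
\end{proof}

\subsection{Expansion in irreducible characters}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
With $\rho_j=e^{2\pi i\theta_j}$, Poisson summation gives
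$$W_n=N^{-n}\sum_{r\in\Z^n}\hat\Phi(r/N)\,m_r,\qquad m_r=\sum_{|j_1|,\ldots,|j_n|\text{ distinct}}\rho_{j_1}^{r_1}\cdots\rho_{j_n}^{r_n}.$$
By the Weyl character formula, $\chi_\lambda=\Delta(B_\lambda)/\Delta(B_0)$, where
\begin{align*}
B_\lambda&=\{\lambda_i+N-i\},&\Delta(B)&=\det(\rho_j^u)_{j,\,u\in B}&&\text{for }\mathrm{GL}_N,\\
B_\lambda&=\{\lambda_i+N/2+1-i\},&\Delta(B)&=\det(\rho_j^u-\rho_j^{-u})_{j>0,\,u\in B}&&\text{for }\mathrm{Sp}_N.
\end{align*}
The product $m_r\Delta(B_0)$ is a sum over the tuples of distinct $u_1,\ldots,u_n\in B_0$. Its terms are the determinants obtained by replacing each $u_a$ with $u_a'=u_a+r_a$. For $\mathrm{Sp}_N$ we take $u_a'=u_a\pm r_a$ and also sum over the signs. Each term is $0$ or $\pm\Delta(B_\lambda)$, where $B_\lambda$ has at most $n$ elements outside $B_0$. Such a $\lambda$ is admissible. Therefore
$$W_n=\sum_{\lambda\text{ admissible}}A_\lambda\chi_\lambda,\qquad\sum_\lambda|A_\lambda|=O(N^n),$$
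and $A_0$ is the Haar mean of $W_n$.

If $\lambda\ne0$, a given element of $B_0\setminus B_\lambda$ must be one of the $u_a$. This leaves $O(N^{n-1})$ tuples $(u_a)$, each with $O(1)$ choices of $r$. Hence $A_\lambda=O(1/N)$. By Proposition \ref{prop:small} the nonzero small weights contribute $O(1/N)$ to the mean of $W_n$.

By the Weyl dimension formula, $\dim E_\lambda=|\det(L_{u_a}(u'_b))_{a,b\le n}|$. Here $L_u$ is the Lagrange interpolation basis on $B_0$ for polynomials of degree less than $N$, or for odd such polynomials in the case of $\mathrm{Sp}_N$. For $\mathrm{GL}_N$ we have
$$|L_u(u_b')|\le\frac{(N+|r_b|)^{N-1}}{u!\,(N-1-u)!}\le\big(2e(1+|r_b|/N)\big)^N.$$
For $\mathrm{Sp}_N$, each $L_u$ is a difference of two Lagrange polynomials on $\{-N/2,\ldots,N/2\}$, and twice this bound holds. So every $\lambda$ arising from $r$ satisfies
\begin{equation}\label{eq:dimE}
\dim E_\lambda\ll\prod_{a=1}^n\big(2e(1+|r_a|/N)\big)^N.
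\end{equation}
For $r/N\in\Omega_n(q)$ this is $O((e/12)^{nN}q^{\vartheta_nN})$. By Proposition \ref{prop:large} the large weights contribute $O(N^n(e/3)^N)$. We conclude that $\mean{W_n}=A_0+O(1/N)$ uniformly in $q$, which proves both theorems.
\end{proof}

\section{1-level density in large characteristic}\label{sec:largep}

Here we combine Proposition \ref{prop:betti} with the method of Sawin \cite{Saw21}, who bounded the singular locus of a closely related variety.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $M^r$ be the mean of $\tr\Theta_f^r$ over $U(\F_q)$. The mean over $\AS_d^0$ is $M^r$ or $0$. By Poisson summation it suffices to show that $\sum_{1\le r\le AN}|M^r|=O_A(1)$. For $r\le5N/4$ this follows from the bound
$$M^r\ll q^{(1/p-1/2)r}+rq^{r/2-(1-1/p)d}$$
of \cite[Theorem 1]{Ent}. Assume from now on that $5N/4<r\le AN$.

Let $Z\subset\A^r$ be the cone defined by $\sum_if(x_i)=0$ for all $f\in V$. Let $Z_1$ be defined in the same way using only the $f$ with $a_d=0$. Give both cones the $\F_q$-structure twisted by an $r$-cycle. More generally, for $Q=q^l$ use the analogous twist over $\F_Q$, so that their $\F_Q$-points are the $\alpha\in\F_{Q^r}$ with $\tr_{Q^r/Q}f(\alpha)=0$ for the relevant $f$. By orthogonality,
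\begin{equation}\label{eq:count}
\sum_{f\in U(\F_Q)}\tr\Theta_f^r=-Q^{-r/2}\big(Q^D\#Z(\F_Q)-Q^{D-1}\#Z_1(\F_Q)\big).
\end{equation}

At a point of either cone where the Jacobian drops rank, all the $x_i$ are zeros of $f'$ for some nonzero $f\in V$. So they take at most $N$ distinct values. Their power sums of degrees $1,\ldots,N$ vanish, so by Vandermonde each nonzero value has multiplicity divisible by $p$. This locus therefore has dimension at most $r/p<r-D$. In particular both cones are complete intersections.

By the theorem of Hooley and Katz \cite{Hoo}, a projective complete intersection of dimension $m$ with singular locus of dimension $\sigma$ has $\#\PP^m(\F_Q)+O(Q^{(m+\sigma+1)/2})$ points. The constant depends only on the degrees and the ambient dimension. The main terms in (\ref{eq:count}) cancel, so the sum is $O_{r,d}(Q^{(D+r/p+1)/2})$.

On the other hand, as in section \ref{sec:density}, $\tr\Theta^r$ is a signed sum of at most $N$ characters satisfying (\ref{eq:dimE}) with $n=1$. By the trace formula and Proposition \ref{prop:betti}, the sum (\ref{eq:count}) equals $\sum_i\pm\omega_i^l$ with $O(N(8e(1+A))^N)$ terms. Cancel equal terms of opposite sign. Letting $l\to\infty$ shows that the remaining terms satisfy $|\omega_i|\le q^{(D+r/p+1)/2}$. Now take $l=1$ and use $D-1\ge(1-1/p)N$. This gives
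$$M^r\ll N\Big(8e(1+A)\,q^{-\frac12(1-\frac{1+A}p)}\Big)^N\le N(e/3)^N,$$
as required. The last assertion of the theorem follows from $p^{-1/(50\sqrt p)}>24/25$.
\end{proof}

\end{document}
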